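\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\EE{\mathbf{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\D{\mathbb{D}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\OO{\mathcal{O}}
\newcommand\Oh{\widehat{\mathcal{O}}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
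\newcommand\fl{\mathfrak{l}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\eps{\varepsilon}
\newcommand\err{\operatorname{err}}
\newcommand\plim{\mathop{\widetilde\lim}}

\begin{document}

\title[Correlations over number fields]{The structure of correlations of multiplicative functions over number fields, at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g_0,\dots,g_k$ be $1$-bounded multiplicative functions on the ring of integers of a number field. We prove a structure theorem for the unweighted averages of $g_0(n+ah_0)\cdots g_k(n+ah_k)$, with no exceptional scales. The averages tend to zero unless the product $g_0\cdots g_k$ is at finite pretentious distance from a twisted Dirichlet character $\chi\xi$. In that case every generalised limit of the averages, taken over ranges proportional to $a$, equals $\xi(a)$ times a uniform limit of $\chi$-isotypic periodic functions of $a$. The structure theorem of Tao and Ter\"av\"ainen is a consequence of the case of the rational field. As applications we obtain the odd order Chowla conjecture in every number field, and Chowla's conjecture for the product of an odd number of translates of a norm form.
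\end{abstract}

\maketitle

\section{Introduction}

We extend the structure theorem of Tao and Ter\"av\"ainen \cite{tt} from $\Z$ to the integers of an arbitrary number field, in a form that needs neither logarithmic averaging nor the notion of weak pretentiousness. The consequences for the Liouville function are the easiest to state, so we begin with them.

\subsection{The Chowla conjecture in number fields}

Chowla \cite{chowla} conjectured that the Liouville function $\lambda$ satisfies
\begin{equation}\label{chowla}
\sum_{n\le X}\lambda(n+h_0)\cdots\lambda(n+h_k)=o(X)
\end{equation}
for distinct integers $h_0,\dots,h_k$. With logarithmic weights, this was proved by Tao \cite{tao} for two shifts and by Tao and Ter\"av\"ainen \cite{tt} for an odd number of shifts. In \cite{tt2} the weights were traded for an exceptional set of scales $X$ of logarithmic density zero. The recent preprint \cite{openai} proves \eqref{chowla} for two shifts at all scales. For an odd number of shifts, Huo, Lian and Ouyang \cite{hlo} treat all scales, but with an additional average over dilations of the shifts.

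Now let $K$ be a number field of degree $d$, let $\OO$ be its ring of integers, and put $V=K\otimes\R$. For $n\in\OO\setminus\{0\}$ let $\Omega_K(n)$ be the number of prime ideal factors of $n$, counted with multiplicity. Put $\lambda_K=(-1)^{\Omega_K}$, and let $\mu_K$ be the M\"obius function of $K$. Mean values and Gowers norms of multiplicative functions have been studied in this setting \cite{dlms,kus,sun}. We know of no earlier result on the analogue of \eqref{chowla} with three or more fixed shifts when $K\neq\Q$, even with logarithmic weights.

\begin{theorem}[Odd order Chowla conjecture in number fields]\label{chow}
Let $h_0,\dots,h_k\in\OO$, let $B\subset V$ be a bounded convex set with non-empty interior, and let $X\to\infty$.
\begin{itemize}
\item[(i)] If $k$ is even, then
\[\sum_{n\in\OO\cap XB}\lambda_K(n+h_0)\cdots\lambda_K(n+h_k)=o(X^d).\]
The same holds for $\mu_K$.
\item[(ii)] Let $\alpha_1,\dots,\alpha_d\in\OO$ be linearly independent over $\Q$, and put $F(\mathbf n)=N_{K/\Q}(n_1\alpha_1+\dots+n_d\alpha_d)$. If $k$ is even and $\mathbf h_0,\dots,\mathbf h_k\in\Z^d$, then
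\[\sum_{\mathbf n\in[1,X]^d}\lambda\big(|F(\mathbf n+\mathbf h_0)\cdots F(\mathbf n+\mathbf h_k)|\big)=o(X^d).\]
\item[(iii)] For every $k$, if $q_0,\dots,q_k\in\N$ are pairwise coprime, then the vector $(\Omega_K(n+h_j)\bmod q_j)_{0\le j\le k}$ becomes equidistributed as $n$ ranges over $\OO\cap XB$.
\end{itemize}
\end{theorem}

Up to a constant factor, the forms in (ii) include every irreducible integral binary quadratic form. For example, $\lambda$ has mean zero on the values of
\[(x^2+y^2)\,((x+1)^2+y^2)\,(x^2+(y+1)^2).\]

\subsection{General multiplicative functions}

Let $\D$ be the closed unit disc. The main theorem of \cite{tt} concerns generalised limits $c(a)$ of logarithmic averages of $\prod_jg_j(n+ah_j)$, where $g_j:\N\to\D$ are multiplicative with product $G$. It says that $c$ vanishes unless
\begin{equation}\label{weak}
\sum_{p\le X}\frac{1-\operatorname{Re}G(p)\overline\chi(p)}{p}=o(\log\log X)
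\end{equation}
for some Dirichlet character $\chi$, and that $c$ is then a uniform limit of $\chi$-isotypic periodic functions. A version for almost all scales is given in \cite{tt2}. For certain powers of a single function, Klurman, Mangerel and Ter\"av\"ainen \cite{kmt} obtained vanishing along a large set of scales as soon as the relevant pretentious distances are infinite.

A \emph{$1$-bounded multiplicative function} on $\OO$ will mean a function of the form
\[g(n)=\gamma(n)\rho(n\OO),\qquad g(0)=0,\]
where $\gamma:K^\times\to S^1$ is a homomorphism and $\rho$ is a $\D$-valued multiplicative function on the non-zero ideals. When $K$ has class number one, these are just the $\D$-valued functions with $g(1)=1$ and $g(mn)=g(m)g(n)$ for coprime non-zero $m,n$.

Let $\chi$ be a character of $(\OO/\mathfrak f)^\times$ for some non-zero ideal $\mathfrak f$, and let $\xi:V^\times\to S^1$ be a continuous character. We say that $G$ \emph{pretends to be} $\chi\xi$ if, for all $n\neq0$ coprime to some fixed non-zero ideal,
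\[G(n)=\chi(n)\xi(n)\rho(n\OO),\qquad\text{where}\qquad\sum_\fp\frac{1-\operatorname{Re}\rho(\fp)}{N\fp}<\infty\]
and $\rho$ is $\D$-valued and multiplicative. We call $G$ \emph{pretentious} if this holds for some $\chi\xi$. For $K=\Q$ this is the usual notion, in which the right side of \eqref{weak} is $O(1)$ and a twist by $n^{it}$ is allowed.

Write $N(x)$ for the absolute value of the norm of $x\in V=\prod_{v\mid\infty}K_v$, and let $x\to\infty$ mean that $\min_v|x_v|\to\infty$. A \emph{generalised limit} $\plim_{x\to\infty}$ is a positive linear functional on the bounded measurable functions on $\{x:\min_v|x_v|\ge1\}$ which agrees with $\lim_{x\to\infty}$ whenever that limit exists. It may be concentrated on an arbitrarily sparse sequence of scales.

\begin{theorem}[Structure of correlations]\label{main}
Let $k\ge0$, let $h_0,\dots,h_k\in\OO$, and let $g_0,\dots,g_k$ be $1$-bounded multiplicative functions on $\OO$ with product $G$. Let $\phi:V\to\C$ be compactly supported and Riemann integrable. For $a\in\OO\setminus\{0\}$ and $x\in V^\times$ put
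\[S_x(a)=\frac1{N(ax)}\sum_{n\in\OO}\phi\Big(\frac n{ax}\Big)g_0(n+ah_0)\cdots g_k(n+ah_k).\]
\begin{itemize}
\item[(i)] If $G$ is not pretentious, then $S_x(a)\to0$ as $x\to\infty$, for every $a$.
\item[(ii)] If $G$ pretends to be $\chi\xi$, then for every generalised limit we have
\[\plim_{x\to\infty}S_x(a)=\xi(a)f(a),\]
where $f$ is a uniform limit on $\OO\setminus\{0\}$ of periodic functions $f_i$. Each $f_i$ is $\chi$-isotypic: $f_i(ab)=\chi(b)f_i(a)$ for all $b$ coprime to the moduli of $f_i$ and $\chi$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cong}
If $G$ is not pretentious, then Theorem \ref{main}(i) remains true when $n$ is restricted to any coset of a subgroup of finite index in $\OO$.
\end{corollary}

The hypothesis cannot be relaxed in general. For $K=\Q$ and $k=0$ the conclusion of the corollary fails for every pretentious $G$, by a theorem of Delange (see \cite[\S1]{kmt}).

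\begin{remark}
Theorem \ref{main} implies the main theorem of \cite{tt} for $a\ne0$. Take $K=\Q$, extend the $g_j$ evenly, let $\plim$ be a generalised limit of logarithmic averages over $x>0$, and take $\phi=1_{[0,1]}$ or $1_{[-1,0]}$. This gives $c(a)=|a|^{it}f_\pm(a)$ for $\pm a>0$, with $f_\pm$ as in (ii). By \cite{hk}, the averages of $c$ over long intervals of a residue class converge, uniformly in the position of the interval. Hence $f_+=f_-$, and both vanish if $t\neq0$.
\end{remark}

\begin{remark}
At a single scale, the range of summation has to be proportional to $a$. The example in \cite[Appendix B]{mrt} is a function $g$ which resembles $n^{iX}$ on $[1,X]$ for a sparse sequence of $X$. Along this sequence the mean of $g(n+a)\overline g(n)$ over $n\le X$ tends to $\int_0^1e^{ia/t}\,dt$. This is not a uniform limit of periodic functions of $a$.
\end{remark}

The statement one would like in the end is the Elliott conjecture over $K$, in which a hypothesis is made on one of the $g_j$ rather than on their product. We do not prove it. In particular, our results say nothing about Theorem \ref{chow}(i) for odd $k$. We also obtain no rate of convergence.

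\subsection{Proof ideas}

Multiplication by a prime $p$ of size $P$ turns the pattern $(n+h_j)_j$ at scale $x$ into the pattern $(m+ph_j)_j$ at scale $Px$, subject to $p\mid m$. The entropy decrement argument of \cite{tao} removes the condition $p\mid m$, but only for most scales. It was observed in \cite{tt2} that no scale is lost if the functions display fewer than $\exp(o(P/\log P))$ patterns on intervals of length $P$.

Our main step is to bring about a similar situation. We replace each $g_j$ by the part $u_j$ which can be predicted from values at other points. This does not change the correlations. We then show that, in a box of side $P$, the values of $u_j$ on the multiples of the primes of size $P$ are approximately described by $o(P^d/\log P)$ bits.

A first, modest, compression comes from integers with many divisors of the same size. Each divisor gives a prediction of $u_j$, and the average of these predictions can be computed from a sparse random sample. The use of such divisors is prompted by Maier and Tenenbaum \cite{mt} and by the composite multipliers in work on two-point correlations \cite{pilatte,openai}. The sampling is in the spirit of Croot and Sisask \cite{cs}. We then overlay dilated copies of this description, much as one builds product codes and Tanner codes \cite{tanner}. Each such step nearly squares the compression rate.

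The outcome is a correlation sequence $F$ for which $F(ap)$ is close to $G(p)$ times the correlation we want. As in \cite{fh,tt}, different dilates of an irrational nilsequence are uncorrelated. This forces $F(ap)$ to be nearly a continuous function of the residue class and the size of $ap$, and the characters $\chi$ and $\xi$ arise from that continuity. We pass between primes and integers by a theorem of Kai \cite{kai}. The entropy decrement argument is used only to show that the distance from $G$ to $\chi\xi$ is finite.

\section{Notation}

Implied constants may depend on $K$, $k$ and the $h_j$. We write $\E_{n\in A}$ for the average over a finite set $A$, and $h_K$ for the class number. The letters $\fp,\fl$ denote prime ideals, and $p$ denotes a generator of a principal prime ideal. The profinite completion of $\OO$ is $\Oh=\prod_\fp\OO_\fp$. It carries its Haar probability measure, as does $\Oh^\times$. We regard $\chi$ as a character of $\Oh^\times$. For an ideal $\fb$, the function $1_\fb$ on $\Oh$ is the indicator of the multiples of $\fb$. For a set $\cD$ of ideals we put $\tau_\cD=\sum_{\fb\in\cD}1_\fb$.

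For $x\in V$ let $\|x\|=\max_v|x_v|$, and put $I(Y)=\{m\in\OO:\|m\|\le Y\}$. \emph{Cubes} in $V$ are taken with respect to a fixed integral basis. By the unit theorem, each principal ideal $\fb$ has a \emph{balanced} generator $b$, meaning that $|b_v|\asymp(N\fb)^{1/d}$ for all $v\mid\infty$. We fix one for each $\fb$. Every residue class modulo an ideal $\fb$ has a representative with $\|m\|\ll(N\fb)^{1/d}$, and has $O(1+Y^d/N\fb)$ elements in $I(Y)$.

We use Landau's prime ideal theorem for the principal class, with error term $O(X\exp(-c\sqrt{\log X}))$ \cite{landau}. We also use Hecke's equidistribution theorem \cite{hecke}: with a suitable normalisation of Lebesgue measure on $V$,
\begin{equation}\label{hecke}
\lim_{P\to\infty}\frac{\log P}{P^d}\sum_p\Psi(p,p/P)=\int_{\Oh^\times\times V}\Psi\qquad\text{for }\Psi\in C_c(\Oh\times V^\times).
\end{equation}
A non-trivial character of $\Oh^\times\times V^\times$ is at positive $L^2$ distance from the constants on some compact set. Summing \eqref{hecke} over a geometric progression of $P$, we deduce for $\zeta\in S^1$ that
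\begin{equation}\label{unique}
\sum_{\fp\text{ principal}}\frac1{N\fp}\sup_{p\OO=\fp}|\chi(p)\xi(p)-\zeta|^2<\infty\quad\Longrightarrow\quad\chi=1,\ \xi=1,\ \zeta=1.
\end{equation}
In particular, a function pretends to be at most one $\chi\xi$.

The following standard consequence of Bernstein's inequality will be used several times. Let $H\ge1$, and consider at most $e^H$ random variables $\Sigma$. Suppose that each is a sum of independent mean zero terms bounded by $\beta$, and has variance at most $\mathcal V$. Then
\begin{equation}\label{bern}
\EE\max|\Sigma|\ll\sqrt{H\mathcal V}+H\beta.
\end{equation}
If instead the $i$th term of each sum is bounded by $\beta_i$, then Hoeffding's inequality gives
\begin{equation}\label{hoeff}
\EE\max|\Sigma|\ll\Big(H\sum_i\beta_i^2\Big)^{1/2}.
\end{equation}

\section{The Furstenberg correspondence principle}\label{sec-furst}

We first reduce Theorem \ref{main} to a model case. After merging equal shifts and translating $n$, we may assume that the $h_j$ are distinct and that $h_0=0$. Write $g_j=\gamma_j\rho_j$. By moving the phases of the $\rho_j(\fp)$ into $\gamma_j$, we may assume that $\rho_j(\fp)\ge0$.

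Suppose that $\sum_\fp(1-\rho_j(\fp))/N\fp$ diverges for some $j$. Bounding $|\rho_j|$ by finitely many of its Euler factors shows that $|g_j|$ has mean zero, and the theorem holds with $f=0$. We may therefore assume that these series converge. Deleting the Euler factors of norm greater than $T$ then changes $\rho_j(n\OO)$ by at most
\[\sum_{N\fp>T}\big((1-\rho_j(\fp))1_{\fp\mid n}+2\cdot1_{\fp^2\mid n}\big).\]
The mean of this tends to zero as $T\to\infty$, because an ideal $\fb$ has $O(N(x)/N\fb)$ non-zero elements $n$ with $\|n/x\|\le1$. After truncating the exponents as well, we have approximated $\rho_j$ in mean by a function $\psi_j:\Oh\to\D$ which depends only on the greatest common divisor with a fixed ideal $\fq$. Similarly we approximate $\phi$ by an element of $C_c(V^\times)$. Both approximations change $\plim S_x(a)$ by an amount which is small uniformly in $a$.

Put $\gamma_*=\gamma_0\cdots\gamma_k$. If $\gamma_*$ pretends to be $\chi\xi$, then so does $G$. A bounded function tends to zero if all its generalised limits vanish. In view of \eqref{unique}, Theorem \ref{main} is thus reduced to the following statement.

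\begin{proposition}\label{model}
Fix a generalised limit, and define $S_x(a)$ using the functions $\gamma_j\psi_j$. Suppose that $\plim S_x(a)\ne0$ for some $a$ and some $\phi\in C_c(V^\times)$. Then $\gamma_*$ pretends to be some $\chi\xi$, and the conclusion of Theorem \ref{main}(ii) holds for this $\chi\xi$ and all $\phi\in C_c(V^\times)$.
\end{proposition}

Write $\gamma=(\gamma_0,\dots,\gamma_k)$, with $\gamma(0)=(1,\dots,1)$. Vectors are multiplied coordinatewise. Let $\mathbb A_f$ be the ring of finite adeles of $K$, and put
\[\mathcal X=V\times\mathbb A_f\times\big((S^1)^{k+1}\big)^K.\]
For a point $y=(y_\infty,y_f,\omega)$ of $\mathcal X$, for $t\in K$ and for $s\in K^\times$, define
\[y+t=(y_\infty,\,y_f+t,\,\omega(\cdot+t)),\qquad sy=(sy_\infty,\,sy_f,\,\gamma(s)\omega(\cdot/s)).\]
Then $s(y+t)=sy+st$. The Riesz representation theorem gives a Radon measure $\mu$ on $\mathcal X$ with
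\[\int\Psi\,d\mu=\plim_{x\to\infty}\frac1{N(x)}\sum_{n\in K}\Psi\big(n/x,\,n,\,(\gamma(n+t))_{t\in K}\big)\qquad(\Psi\in C_c(\mathcal X)).\]
The substitutions $n\mapsto n+t$ and $n\mapsto sn$ show that $\mu$ is invariant under all translations and dilations. Its projection to $V\times\mathbb A_f$ is a Haar measure. We call $y_\infty$ and the components $y_\fp$ of $y_f$ the \emph{adelic coordinates} of $y$. Divisibility conditions on $y$, and functions on $\Oh$ evaluated at $y$, refer to $y_f$.

An \emph{eigenfunction} is a bounded measurable function $\varphi$ on $\mathcal X$ such that $\varphi(sy)=\gamma'(s)\varphi(y)$ almost everywhere, for some homomorphism $\gamma':K^\times\to S^1$. Products and conjugates of eigenfunctions are eigenfunctions, and so is $\mathbf g_j(y)=\omega_j(0)$. Let $\mathcal G$ be the $\sigma$-algebra generated by the adelic coordinates and by all functions $y\mapsto\varphi(y+t)$, where $\varphi$ is an eigenfunction and $t\in K\setminus\{0\}$. It is invariant under dilations, and $\mu$ is $\sigma$-finite on it. Define
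\[u_j=\EE(\mathbf g_j\mid\mathcal G),\qquad u=(u_0,\dots,u_k).\]
Then $u$ takes values in $\D^{k+1}$, and
\begin{equation}\label{equiv}
u(sy)=\gamma(s)u(y)\qquad(s\in K^\times).
\end{equation}

For a non-zero ideal $\fb$, for $a\in\OO\setminus\{0\}$ and for $t\in V^\times$, put
\begin{equation}\label{Cdef}
C_\fb(a,t)=N(t/a)\,N\fb\int_{y_f\in\fb\Oh}\phi(ty_\infty/a)\prod_{j=0}^k(\psi_ju_j)(y+ah_j)\,d\mu(y).
\end{equation}
This is continuous in $t$. We claim that
\begin{equation}\label{SC}
\plim_{x\to\infty}S_x(a)=C_\OO(a,1).
\end{equation}
With $\mathbf g_j$ in place of $u_j$, this is the definition of $\mu$. The factors can be replaced one at a time: after translating $y$ by $-ah_j$, every factor other than $\mathbf g_j(y)$ is $\mathcal G$-measurable. Finally, \eqref{equiv} gives
\begin{equation}\label{Cdil}
C_{\ell\fb}(\ell a,t)=\gamma_*(\ell)C_\fb(a,t)\qquad\text{for non-zero }\ell\in\OO\text{ coprime to }\fq.
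\end{equation}

\section{Compression at a single scale}\label{sec-comp}

For $Y\ge1$ and $\kappa\ge4$, let $\EE_{Y,\kappa}$ denote $Y^{-d}$ times the integral with respect to $\mu$ over the region
\[\{y:\ y_f\in\Oh,\ \ Y/\kappa\le|y_v|\le\kappa Y\text{ for all }v\mid\infty\}.\]
Its total mass is $O_\kappa(1)$. On this region the adelic coordinates are independent, and each $y_\fp$ is uniformly distributed in $\OO_\fp$.

A \emph{code} on a finite set $I\subset\OO$ assigns to each $y$ a finite non-empty set $\cF(y)$ of functions $I\to\D^{k+1}$, called \emph{codewords}. Its \emph{entropy} is $\sup_y\log|\cF(y)|$. It is \emph{based at} a set $\cS$ of primes if $\cF(y)$ depends only on $y_\infty$ and on the $y_\fp$ with $\fp\in\cS$. Each code below is constant on the pieces of a finite measurable partition, so no problem of measurability arises. This section is devoted to the following result.

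\begin{proposition}[Compression]\label{compress}
Let $\kappa\ge4$ and $\eps>0$. There are arbitrarily large $P$ for which the following holds. Let $\cP$ be the set of principal primes with $(P/\kappa)^d\le N\fp\le(\kappa P)^d$. Then there is a code $\cF$ on $I(\kappa P)$, based at a set disjoint from $\cP$ and of entropy at most $\eps|\cP|$, with codewords $v_y\in\cF(y)$ such that
\[\EE_{P,\kappa}\sum_{\fp\in\cP}\ \sum_{\substack{m\in I(\kappa P)\\ \fp\mid y+m}}|u(y+m)-v_y(m)|\le\eps|\cP|.\]
\end{proposition}

In the rest of the section, all objects may depend on an integer $L\to\infty$, to which the $o(\cdot)$ notation refers. The widths $\kappa$ are fixed, and implied constants may depend on them.

\subsection{Blocks}

\begin{definition}\label{block}
A \emph{block} of width $\kappa$ consists of a size $Y$, a set $\cS$ of primes of norm at most $Y^d$, a weight $w:\Oh\to[0,1]$ which depends only on the valuations at $\cS$, and a code $\cF$ on $I(\kappa Y)$ based at $\cS$. Its \emph{mass} is $M=Y^d\int w$. We require the following.
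\begin{itemize}
\item[(B1)] There are codewords $c_y\in\cF(y)$ with
\[\EE_{Y,\kappa}\sum_{m\in I(\kappa Y)}w(y+m)\,|u(y+m)-c_y(m)|=o(M).\]
\item[(B2)] There are $T>0$ and a set $\cD$ of principal ideals, composed of primes in $\cS$ and of norm $\asymp Y^d$ with absolute implied constants, such that $\int|w-\tau_\cD/T|=o(\int w)$.
\end{itemize}
The block has \emph{rate} $\eta$ if $\cF$ has entropy at most $\eta M$, where $\eta=o(1)$ and $\eta M\ge1$.
\end{definition}

Note that $MT\asymp|\cD|$ and $1/\eta\le M\le Y^d$.

\begin{lemma}\label{base}
For every $\kappa$ there is a block of width $\kappa$, with $\log\log Y\ll L$ and of rate $\exp(-L^{3/2})$.
\end{lemma}

\begin{proof}
We first construct the weight. Let $\mathcal Q$ be the set of principal primes with $L<\log\log N\fp\le2L$, and put
\[L'=\sum_{\fp\in\mathcal Q}\frac1{N\fp}\asymp L,\qquad Z=\lceil2e^L\rceil,\qquad\Delta=Z^{L'}.\]
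Thus $\log\Delta\asymp L^2$. Let $\cD^*$ be the set of products of $Z$ distinct primes of $\mathcal Q$. Sorting by dyadic ranges of the norm splits $\cD^*$ into at most $J=e^{4L}$ classes.

Consider the pairs $(\fb,z)\in\cD^*\times\Oh$ with $\fb\mid z$, measured by counting measure times Haar measure. Their total mass is at least $(L'-1)^Z/Z!\ge Z^{-Z}$. By Chebyshev's inequality, for all but a proportion $o(1)$ of the pairs, $z$ has $j=(1+o(1))L'$ prime factors in $\mathcal Q$ which do not divide $\fb$. For these pairs
\[\tau_{\cD^*}(z)=\binom{Z+j}{j}=\Delta^{1+o(1)}.\]
The pairs for which the class of $\fb$ contains fewer than $\tau_{\cD^*}(z)/J^2$ divisors of $z$ form a proportion at most $1/J$. So do the pairs whose class carries less than $J^{-2}$ of the total mass. Since $J=\Delta^{o(1)}$, we can find $\delta=o(1)$ and a class $\cD$, with norms in $[Y^d,2Y^d)$ say, with the following properties. Write $\tau=\tau_\cD$, and call $z$ \emph{good} if $\Delta^{1-\delta}\le\tau(z)\le\Delta^{1+\delta}$. Then
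\begin{equation}\label{good}
\int\tau\,1_{\text{not good}}=o\Big(\int\tau\Big),\qquad\int\tau\ge J^{-2}Z^{-Z}.
\end{equation}
Put $T=\Delta^{1+\delta}$ and $w=\tau1_{\text{good}}/T$, so that (B2) holds. We have $\log\log Y\ll L$ and $Y^d\ge\frac12\exp(Ze^L)$. Hence the primes of $\mathcal Q$ have norm at most $Y^d$, and $M=Y^{d-o(1)}\ge\exp(L^{3/2})$.

We now construct the code. Fix $\eps>0$ and a large constant $C$. Since $u$ is $\mathcal G$-measurable, there is a function $\Phi$ with $\EE_{1,C\kappa}|u-\Phi|\le\eps$ which is a finite sum of monomials
\[\alpha(y)\,\varphi_1(y+t_1)\cdots\varphi_\ell(y+t_\ell).\]
Here the $\varphi_i$ are eigenfunctions, the $t_i$ are distinct elements of $q^{-1}\OO$, and $\alpha$ is a vector-valued simple function of $y_\infty$ and $y_f\bmod q$. The natural numbers $\ell$ and $q$ depend on $\eps$ but not on $L$. Let $\cS$ consist of $\mathcal Q$ and the primes dividing $q$. For large $L$ the set $\mathcal Q$ is coprime to $q$, so that $\tau$ is defined on $q^{-1}\Oh$.

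An \emph{edge} is a pair $(m,\fb)\in I(\kappa Y)\times\cD$ with $\fb\mid y+m$. Call it good if $y+m$ and all the points $y+m+bt_i$ are good. Given that $\fb\mid y+m$, these points have the same distribution at the primes of $\mathcal Q$. By \eqref{good}, the mean number of edges which are not good is therefore $o(|\cD|)$. If $y+m$ is good, then \eqref{equiv} gives
\[u(y+m)=\frac1{\tau(y+m)}\sum_{\fb\in\cD:\ \fb\mid y+m}\gamma(b)\,u\Big(\frac{y+m}b\Big).\]
On the right side, replace $u$ by $\Phi$ and delete the edges which are not good. The result is a multilinear polynomial in the values $\varphi_i(y+m+bt_i)$, with coefficients determined by $y_\infty$ and the $y_\fp$, $\fp\in\cS$. Round these values to a sufficiently fine finite set, independent of $L$, and call the outcome $v(m)$. By the dilation invariance of $\mu$,
\[\EE_{Y,\kappa}\sum_mw(y+m)|u(y+m)-v(m)|\ll\eps|\cD|/T\ll\eps M\]
for large $L$, with an implied constant independent of $\eps$.

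The function $v$ involves only values at good points $y+m'$ with $m'\in q^{-1}\OO$ and $\|m'\|\ll_\eps Y$. Each $\fb\in\cD$ divides $O_\eps(1)$ of these points, so there are $O_\eps(|\cD|\Delta^{\delta-1})=O_\eps(\Delta^{2\delta}M)$ of them. Select each one independently with probability $\theta=\Delta^{-1/(2\ell)}$. Multiply the values at selected points by $1/\theta$, and replace the other values by zero. This gives an unbiased estimator of $v(m)$.

Two monomials belonging to edges $(m,\fb)$ and $(m,\fb')$ are independent unless $bt=b't'$ for two of the shifts $t,t'$ in $\Phi$. Given $\fb$, this leaves $O_\eps(1)$ choices for $\fb'$. The variance of the estimator is thus $O_\eps(\theta^{-\ell}\Delta^{\delta-1})=o(1)$. By Markov's inequality, for each $y$ there is a selection of $O_\eps(\theta\Delta^{2\delta}M)$ points whose estimator differs from $v$ by $o(\sum_mw(y+m))$ in the weighted $\ell^1$ norm.

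Let $\cF(y)$ consist of the estimators arising from all selections of this size and all rounded values, projected to $\D^{k+1}$ and set to zero where $w$ vanishes. Its entropy is
\[O_\eps\big(\theta\log(1/\theta)\Delta^{2\delta}M\big)=\Delta^{-1/(2\ell)+o(1)}M\le\exp(-L^{3/2})M.\]
Letting $\eps\to0$ sufficiently slowly with $L$ gives (B1).
\end{proof}

\subsection{Averages of codewords}

The next lemma is the source of the improvement in the rate.

\begin{lemma}\label{square}
Let $X$ be a finite set with a weight $w:X\to[0,1]$. Let $(X_b)_{b\in B}$ be a finite family of subsets such that each point of $X$ lies in exactly $D$ of them, and any two have at most one common point. For each $b$ let $\cF_b$ be a set of at most $e^H$ functions $X_b\to\D^{k+1}$, extended by zero, where $H\ge1$. Let $0<\theta\le1/3$. Then there is a set $\cF$ of functions $X\to\D^{k+1}$ with
\[\log|\cF|\ll\theta\log(1/\theta)H|B|\]
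and the following property. For every choice of $c_b\in\cF_b$ there is $c\in\cF$ such that
\[\sum_Xw\,\Big|c-\frac1D\sum_bc_b\Big|^2\ll\frac{w(X)}D+\frac{H|B|}\theta.\]
\end{lemma}

\begin{proof}
Use the inner product with weight $w$. For a tuple $(c_b)$ and a set $S\subset B$, put
\[\operatorname{disc}(S)=\sum_b\max_{c\in\cF_b}\Big|\Big\langle c,\sum_{b'\ne b}\Big(1-\frac{1_S(b')}\theta\Big)c_{b'}\Big\rangle\Big|.\]
Let $S$ contain each $b'$ independently with probability $\theta$. For $c\in\cF_b$ and $b'\ne b$ we have $|\langle c,c_{b'}\rangle|\ll w(X_b\cap X_{b'})\le1$, and the sum of these bounds over $b'$ is at most $Dw(X_b)$. By \eqref{bern},
\[\EE\operatorname{disc}(S)\ll\sum_b\Big(\sqrt{HDw(X_b)/\theta}+H/\theta\Big)\ll D\Big(w(X)+\frac{DH|B|}\theta\Big),\]
where we used $\sqrt{HDw(X_b)/\theta}\le w(X_b)+DH/\theta$. Call $S$ \emph{suitable} for the tuple if $|S|\le3\theta|B|$ and $\operatorname{disc}(S)$ is at most three times this bound. By Markov's inequality, every tuple has a suitable set $S$. We call $(S,(c_b)_{b\in S})$ a \emph{description} of the tuple.

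There are $\exp(O(\theta|B|(H+\log(1/\theta))))$ descriptions. For each one that occurs, choose a tuple $(c_b')$ with that description, and put $D^{-1}\sum_bc'_b$ in $\cF$. If $(c_b)$ has the same description, then $\beta_b=c_b-c_b'$ vanishes for $b\in S$. Hence
\[\Big\|\sum_b\beta_b\Big\|^2=\sum_b\|\beta_b\|^2+\sum_b\Big\langle\beta_b,\sum_{b'\neq b}\Big(1-\frac{1_S(b')}\theta\Big)\beta_{b'}\Big\rangle\ll Dw(X)+\frac{D^2H|B|}\theta,\]
because $S$ is suitable for both tuples. Dividing by $D^2$ finishes the proof.
\end{proof}

\subsection{Sampling and decoding}

Fix $\kappa$, and let $\kappa'=C\kappa^2$ for a large constant $C$. In this subsection and the next we are given a block of width $\kappa'$ and rate $\eta$, with the notation of Definition \ref{block}.

A \emph{system} $\cB$ is a finite sequence of disjoint finite non-empty sets of principal primes. All these primes are required to have norm greater than $Y^{4d}$, and the sum of their reciprocal norms is required to be $o(1)$. We identify $\cB$ with the set of products of one prime from each set. Let $1_\cB(z)$ indicate that the part of $z$ composed of the primes of the system is exactly an element of $\cB$. Put $\sigma_\cB=\int1_\cB$ and $W_\cB=1_\cB/\sigma_\cB$. The empty system has $W_\cB=1$. We have
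\begin{equation}\label{Wtau}
\sigma_\cB=(1-o(1))\sum_{\fb\in\cB}\frac1{N\fb},\qquad W_\cB\le\frac{\tau_\cB}{\sigma_\cB},\qquad\int\Big(\frac{\tau_\cB}{\sigma_\cB}-W_\cB\Big)=o(1).
\end{equation}
Define
\[\err(\cB)=\frac1M\EE_{Y,\kappa'}\sum_{m\in I(\kappa'Y)}(W_\cB w)(y+m)\,|u(y+m)-c_y(m)|.\]
Call $\cB$ \emph{faithful} if $\err(\cB)=o(1)$ and $\sigma_\cB\ge\eta^{1/3}$. By (B1), the empty system is faithful.

\begin{lemma}[Sampling]\label{sample}
If $\cB$ is faithful, then uniformly for all sets $I\subset I(\kappa'Y)$,
\[\EE_{Y,\kappa'}\max_{c\in\cF(y)}\Big|\sum_{m\in I}\big((W_\cB-1)w\big)(y+m)\,|u(y+m)-c(m)|\Big|=o(M).\]
\end{lemma}

\begin{proof}
By (B1) and the bound on $\err(\cB)$, we may replace $u(y+m)$ by $c_y(m)$. We then take the maximum over all pairs of codewords. Condition on $y_\infty$ and the $y_\fp$ with $\fp\in\cS$, which fixes $w(y+\cdot)$ and $\cF(y)$.

The elements of $I$ are distinct modulo each prime $\fp$ of $\cB$. Hence the $\fp$-adic valuations of the $y+m$ are within total variation distance $O(|I|^2/N\fp^2)$ of being independent. Summing over $\fp$, we may treat the variables $W_\cB(y+m)$ as independent, at the cost of an error $O(Y^{-2d}\sigma_\cB^{-1}M)=o(M)$. For independent variables, \eqref{hoeff} bounds the conditional expectation by $O(\sigma_\cB^{-1}(\eta M\sum_mw(y+m))^{1/2})$. The mean of this is $O(\eta^{1/6}M)$.
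\end{proof}

Now let $P\ge1$. Say that an ideal has \emph{size} $P$ if its norm lies between $(P/\kappa)^d$ and $2(\kappa P)^d$. Abbreviate $\EE_{PY,\kappa}$ to $\EE$. For a function $c$ on $I(\kappa PY)$ and a weight $W$ on $\Oh$, put
\[\|c\|_W=\frac1{P^dM}\sum_{m\in I(\kappa PY)}(wW)(y+m)\,|c(m)|.\]
Inside this norm, $u$ stands for the function $m\mapsto u(y+m)$.

Let $\fa$ be a principal ideal of size $P$, coprime to $\cS$, with balanced generator $a$. Choose for each class modulo $\fa$ a representative $m_0$ with $\|m_0\|\ll(N\fa)^{1/d}$. Under the substitution
\begin{equation}\label{rescale}
y+m_0=ay',\qquad m=m_0+am',
\end{equation}
we have $u(y+m)=\gamma(a)u(y'+m')$ and $w(y+m)=w(y'+m')$. If $m\in I(\kappa PY)$, then $m'\in I(\kappa'Y)$. Moreover, for $\Psi\ge0$,
\begin{equation}\label{rescale2}
\EE\,1_{\fa\mid y+m_0}\Psi(y')\le P^{-d}\,\EE_{Y,\kappa'}\Psi.
\end{equation}
On the class of $m_0$, the functions $m\mapsto\gamma(a)c(m')$ with $c\in\cF(y')$ will be called \emph{$\fa$-codewords}. They depend only on the coordinates of $y$ at infinity and at $\cS$. They are therefore defined on every class, whether or not $\fa\mid y+m_0$.

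Given a system $\cB$ and a function $c$ on $I(\kappa PY)$, define $D_\fa c$ as follows. On each class modulo $\fa$, it is the $\fa$-codeword closest to $c$ in the norm $\|\cdot\|_{W_\cB}$, with ties broken by a fixed rule. The map $D_\fa$ depends only on the coordinates of $y$ at infinity, at $\cS$ and at the primes of $\cB$.

\begin{lemma}[Decoding]\label{decode}
Let $\cA$ be a system whose elements have size $P$. Let $\cB$ and $\cB'$ be faithful systems, neither of which shares a prime with $\cA$. Let $c:I(\kappa PY)\to\D^{k+1}$ depend measurably on $y$, and suppose that $\EE\|u-c\|_{W_\cA W_\cB}=o(1)$. Then, with $D_\fa$ defined using $\cB$,
\[\frac1{\sigma_\cA}\sum_{\fa\in\cA}\EE\|u-D_\fa c\|_{1_\fa W_{\cB'}}=o(1).\]
\end{lemma}

\begin{proof}
For a family of functions $(c_\fa)$, write $d_W(c_\fa)=\sigma_\cA^{-1}\sum_\fa\EE\|u-c_\fa\|_{1_\fa W}$. We have $\sigma_\cA\asymp|\cA|/P^d$, and each $\fa$ has $O(P^d)$ residue classes. So \eqref{rescale2} and Lemma \ref{sample} show that
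\begin{equation}\label{dW}
d_{W_\cB}(c_\fa)=d_1(c_\fa)+o(1)=d_{W_{\cB'}}(c_\fa)+o(1)
\end{equation}
whenever the $c_\fa$ are $\fa$-codewords, however they depend on $y$. By (B1) there are $\fa$-codewords $c_\fa^*$ with $d_1(c_\fa^*)=o(1)$. By the hypothesis and \eqref{Wtau}, we have $d_{W_\cB}(c)=o(1)$. The definition of $D_\fa$ and the triangle inequality now give
\[d_{W_\cB}(D_\fa c)\le2d_{W_\cB}(c)+d_{W_\cB}(c^*_\fa)=o(1).\]
Another application of \eqref{dW} completes the proof.
\end{proof}

\subsection{Amplification}

\begin{lemma}\label{amp}
Suppose that the given block has $\log\log Y\ll L$. Let $r\to\infty$ be an integer with
\begin{equation}\label{rcond}
r^2(L+r^4)=o(\log(1/\eta)).
\end{equation}
Then there are a number $P$ with $\log\log P\ll L+r^4$, a faithful system $\cB$ whose elements have norms in $[P^d,e^2P^d]$, and a code $\cF^*$ on $I(\kappa PY)$, with the following properties. Let $\cP$ and $\cP'$ be the sets of principal primes with norm in $[(P/\kappa)^d,(\kappa P)^d]$ and in $((\kappa P)^d,2(\kappa P)^d]$ respectively.
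\begin{itemize}
\item[(i)] $\cP$ and $\cP'$ are faithful systems.
\item[(ii)] $\cF^*$ is based at a set $\cS^*$ of primes of norm $o(P^d)$, which contains $\cS$ and the primes of $\cB$.
\item[(iii)] Put $\eta^*=\eta^{(3/2)^r/2}$. Then $\cF^*$ has entropy at most $\eta^*P^dM\sigma_\cB$, and this number is at least $1$.
\item[(iv)] There are codewords $c\in\cF^*(y)$ such that $\EE\|u-c\|_{W_\cB W}=o(1)$ for each of $W=1$, $W_\cP$, $W_{\cP'}$.
\end{itemize}
In particular, $(PY,\cS^*,w1_\cB,\cF^*)$ is a block of width $\kappa$ and rate $\eta^*$.
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the primes.} Put $R=r^2$ and $A=\log\log Y^d$. For $s\in\N$ let $\cP(s)$ be the set of principal primes with $s\le R\log N\fp<s+1$. For $1\le i\le R$ choose independently an integer $s_i$ with
\[A+2iR\le\log(s_i/R)\le A+(2i+1)R,\]
with probability proportional to $1/s_i$. In these ranges, the prime ideal theorem gives $\sigma_{\cP(s)}=(1+O(1/R))/(h_Ks)$. Put $Q_i=\exp(s_i/R)$ and $P^d=Q_1\cdots Q_R$. Then $\log\log P\ll L+r^4$, and
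\begin{equation}\label{lac}
Q_i\ge(Y^dQ_1\cdots Q_{i-1})^5.
\end{equation}
For $\omega\in\{0,1\}^R$ let $\cB^\omega$ be the system $(\cP(s_i+\omega_i))_{1\le i\le R}$. Its elements have norms in $[P^d,e^2P^d]$. Write $\cB^0$ and $\cB^1$ for the systems with constant $\omega$. By \eqref{rcond}, the densities $\sigma$ of the systems $\cB^\omega$, $\cP$ and $\cP'$ are all $\eta^{o(1)}$.

For any one of these systems, let $\overline W$ be the average of its weight $W$ over the choice of the $s_i$. We claim that $\int\overline W{}^2\ll1$. The average of $W_{\cP(s_i+\omega_i)}(z)$ is at most $(1+O(1/R))h_K/R$ times the number of principal prime divisors of $z$ in the $i$th range. That number has mean $R/h_K+O(1)$ and variance $O(R)$. The average therefore has second moment at most $1+O(1/R)$. The $R$ ranges are disjoint, so the claim follows for $\cB^\omega$.

For $\cP$ and $\cP'$, fix $s_1,\dots,s_{R-1}$. A prime $\fp$ belongs to $\cP\cup\cP'$ for $O(R)$ values of $s_R$, each of probability $O(1/(R^2\log N\fp))$. When it does, the densities of $\cP$ and $\cP'$ are $\asymp1/\log N\fp$. So $\overline W(z)$ is $O(1/R)$ times the number of prime divisors of $z$ in a set of primes whose reciprocal norms sum to $O(R)$. This proves the claim.

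Since $\overline W$ is independent of $w$, the Cauchy--Schwarz inequality and (B1) show that $\err$ has mean $o(1)$ for each of these systems, uniformly in $\omega$. We can therefore fix the $s_i$ so that $\cB^0$, $\cB^1$, $\cP$, $\cP'$ are faithful and $\E_\omega\err(\cB^\omega)=o(1)$. Let $\cS^*$ consist of $\cS$ and the primes of $\cB^0$ and $\cB^1$.

\emph{Step 2: a code on the overlaps.} The weight $W^*=W_{\cB^\omega}W_{\cB^{1-\omega}}$ does not depend on $\omega$. Let $X$ be the set of $m\in I(\kappa PY)$ with $W^*(y+m)\ne0$, weighted by $w(y+m)$. With $M^*=P^dM\sigma_{\cB^0}\sigma_{\cB^1}$, we have
\[\|c\|_{W^*}=\frac1{M^*}\sum_Xw|c|,\qquad\EE\,w(X)\ll M^*.\]
For $0\le j\le r$, let $\cA_j$ be the set of products of one prime from $\cP(s_i)\cup\cP(s_i+1)$ for each $i>jr$. Thus $\cA_r=\{\OO\}$. For $\fa\in\cA_j$ put $X_\fa=\{m\in X:\fa\mid y+m\}$. Each point of $X$ lies in exactly $2^{R-jr}$ of these sets. Set
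\[\eta_j=\eta^{(3/2)^j/2},\qquad H_j=\eta_jM^*/|\cA_j|.\]
Since $|\cA_0|\ll P^d$, we have $H_0\ge\eta^{1/2+o(1)}M\ge\eta M\ge1$. We also have $H_j\ge H_{j-1}$. Indeed, \eqref{lac} and $1/\eta\le Y^d$ give $|\cA_{j-1}|/|\cA_j|\ge Q_{jr}^{1/2}\ge\eta_{j-1}^{-1/2}$.

For $\fa\in\cA_j$ we construct a set $\cF_\fa$ of at most $e^{H_j}$ functions on $X_\fa$, depending only on the coordinates of $y$ at infinity and at $\cS^*$. We also choose $c_\fa\in\cF_\fa$, and put
\[v_j=2^{jr-R}\sum_{\fa\in\cA_j}c_\fa.\]
For $j=0$, let $\cF_\fa$ consist of the $\fa$-codewords, and let $c_\fa$ be the one given by $c_{y'}$ in (B1). By \eqref{rescale2},
\[\EE\|u-v_0\|_{W^*}\le\E_\omega\frac1{\sigma_{\cB^\omega}}\sum_{\fa\in\cB^\omega}\EE\|u-c_\fa\|_{1_\fa W_{\cB^{1-\omega}}}\ll\E_\omega\err(\cB^{1-\omega})=o(1).\]

Let $j\ge1$ and $\fa\in\cA_j$. The sets $X_{\fa'}$, where $\fa'\in\cA_{j-1}$ is a multiple of $\fa$, cover each point of $X_\fa$ exactly $2^r$ times. The least common multiple of two distinct such $\fa'$ has norm at least $Q_{(j-1)r+1}\prod_{i>(j-1)r}Q_i$. By \eqref{lac}, this exceeds the norm of any difference of two elements of $I(\kappa PY)$. Two of the sets therefore have at most one common point.

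Apply Lemma \ref{square} with $D=2^r$, $H=H_{j-1}$ and $\theta=2^r\eta_{j-1}$. By \eqref{rcond}, $\theta\log(1/\theta)=o(\eta_{j-1}^{1/2})$ uniformly in $j$. The resulting set $\cF_\fa$ thus has at most $e^{H_j}$ elements. Let $c_\fa$ be its approximation to $2^{-r}\sum_{\fa'}c_{\fa'}$. By convexity,
\[\sum_Xw|v_j-v_{j-1}|^2\ll2^{jr-R}\sum_{\fa\in\cA_j}\Big(2^{-r}w(X_\fa)+\frac{H_{j-1}|\cA_{j-1}|}{\theta|\cA_j|}\Big)\le2^{-r}(w(X)+M^*).\]
It follows that $\EE\|v_r-v_0\|_{W^*}\ll r2^{-r/2}$. Hence $\EE\|u-v_r\|_{W^*}=o(1)$, and $v_r$ lies in the code $\cF_\OO$, whose entropy is at most $H_r=\eta^*M^*$.

\emph{Step 3: decoding.} Define $D_\fa$ using $\cB^1$. To each $v\in\cF_\OO$ associate the function which equals $D_\fa v(m)$ if $1_{\cB^0}(y+m)=1$ and $\fa\in\cB^0$ divides $y+m$, and which vanishes otherwise. Let $\cF^*(y)$ be the set of these functions, and take $\cB=\cB^0$. Properties (i)--(iii) have been established. Property (iv) follows by applying Lemma \ref{decode} to $v_r$, with the systems $\cB^0$ and $\cB^1$ in the roles of $\cA$ and $\cB$.

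The new weight $w1_\cB$ has mass $P^dM\sigma_\cB$. It satisfies (B1) by (iv). By \eqref{Wtau}, it satisfies (B2) with the set of products $\cD\cB$.
\end{proof}

\subsection{Proof of Proposition \ref{compress}}

Write $\kappa_0$ for the width in the proposition, and let $\kappa$ be a large constant multiple of $\kappa_0$. Start with a sufficiently wide block from Lemma \ref{base}. Apply Lemma \ref{amp} with $r=\lfloor L^{1/5}\rfloor$, which satisfies \eqref{rcond}. We obtain a block of width $\kappa'$, for which we again use the letters $Y,w,M,\eta,\cD,T$. It satisfies
\[\log\log Y\ll L,\qquad\log(1/\eta)\ge(3/2)^{\lfloor L^{1/5}\rfloor}.\]
We may therefore apply Lemma \ref{amp} again, now with $r=L^2$. Let $P,\cB,\cF^*,c$ be its output. Since $\log Y\le e^{O(L)}$ and $\log\log P\ll L^8$, the entropy of $\cF^*$ is at most
\begin{equation}\label{tiny}
\exp\big(-(3/2)^{L^2}\big)(PY)^d\le\frac{|\cP'|}{(Y^d\log P)^3}.
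\end{equation}

From now on, define $D_\fp$ using $\cB$. For a codeword $c$ let $\tilde c(m)=D_\fp c(m)$ if $1_\cP(y+m)=1$ and $\fp\in\cP$ divides $y+m$, and let $\tilde c(m)=0$ otherwise. Lemma \ref{decode} with $\cA=\cP$ gives
\[\EE\|u-\tilde c\|_{W_\cP}=o(1),\qquad\EE\|u-\tilde c\|_{W_\cP W_{\cP'}}=o(1).\]
The function $\tilde c$ depends on the coordinates of $y$ at $\cP$, and we use $\cP'$ to remove this dependence. Apply Lemma \ref{decode} with $\cA=\cP'$ and $\cB'=\cP$. Together with the last estimate and \eqref{Wtau}, it gives $\EE\,\Xi(c)=o(1)$, where
\[\Xi(c)=\frac1{\sigma_{\cP'}}\sum_{\fp'\in\cP'}\|\tilde c-D_{\fp'}c\|_{1_{\fp'}W_\cP}.\]

Condition on the adelic coordinates outside $\cP'$. This fixes $\cF^*(y)$ and the maps $c\mapsto\tilde c$ and $D_{\fp'}$. For each fixed codeword, $\Xi(c)$ is then a sum of $|\cP'|$ independent terms, each of size $O(Y^d\log P/|\cP'|)$. Its conditional mean is
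\[\sum_{\fp'\in\cP'}\frac{\|\tilde c-D_{\fp'}c\|_{W_\cP}}{\sigma_{\cP'}N\fp'}\ge\|\tilde c-c^\circ\|_{W_\cP},\]
where $c^\circ$ is the average of the $D_{\fp'}c$ with weights proportional to $1/N\fp'$. By \eqref{hoeff} and \eqref{tiny}, the largest deviation of $\Xi(c)$ from its conditional mean, over all codewords, has expectation $o(1)$. Therefore
\[\EE\|u-c^\circ\|_{W_\cP}=o(1).\]
The functions $c^\circ$ form a code based at $\cS^*$, of entropy $o(|\cP|)$.

It remains to remove the weight $w$. By (B2) and \eqref{Wtau}, we may replace $wW_\cP$ in the last estimate by $\tau_\cD\tau_\cP/(T\sigma_\cP)$. Recall that $MT\asymp|\cD|$ and $P^d\sigma_\cP\asymp|\cP|$. By the pigeonhole principle there are $\fb\in\cD$ and a class $m_0$ modulo $\fb$ such that
\[Y^d\,\EE\,1_{\fb\mid y+m_0}\sum_{\substack{m\in I(\kappa PY)\\ m\equiv m_0\ (\fb)}}\tau_\cP(y+m)\,|u(y+m)-c^\circ(m)|=o(|\cP|).\]
Substitute $y+m_0=by'$ and $m=m_0+bm'$, with $\|m_0\|\ll Y$, and put $v_{y'}(m')=\overline{\gamma(b)}\,c^\circ(m)$. Since $\kappa/\kappa_0$ is large, $y'$ covers the region defining $\EE_{P,\kappa_0}$, and $m'$ covers $I(\kappa_0P)$. The set of primes in the proposition is a subset of $\cP$ of comparable cardinality. Taking $L$ large completes the proof.\qed

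\section{Approximate isotypy and the entropy decrement argument}

For each integer $i\ge4$, apply Proposition \ref{compress} with $\kappa=i$ and $\eps=i^{-2d}$, choosing $P=P_i\ge e^i$. We suppress the index $i$, and in this section $o(1)$ refers to $i\to\infty$. Extend the functions $v_y=(v_{y,0},\dots,v_{y,k})$ by zero. For $\phi\in C_c(V^\times)$, a non-zero ideal $\fb$ and $n\in\OO$, define
\begin{equation}\label{Fdef}
\begin{split}
F_\fb(n)=\frac{N\fb}{P^d}\int_{y_f\in\Oh}&\phi\Big(\frac{y_\infty}P\Big)\,\E_{m\in I(P)}1_\fb(y+m)\\
&\times\prod_{j=0}^k\psi_j(y+m+nh_j)\,v_{y,j}(m+nh_j)\,d\mu(y).
\end{split}
\end{equation}
These functions are bounded uniformly in $n$ and $i$.

\begin{proposition}[Approximate isotypy]\label{iso}
Fix $\phi$, $\fb$, a non-zero $a\in\OO$ and a compact cube $U\subset V^\times$. Then
\[\E_{p\in PU}\big|F_\fb(ap)-\gamma_*(p)C_\fb(a,ap/P)\big|=o(1).\]
\end{proposition}

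\begin{proof}
The number of $p\in PU$ is $n_U\asymp P^d/\log P$, so that $\eps|\cP|=o(n_U)$. For large $i$, each such $p$ is coprime to $\fb\fq$ and generates a member of $\cP$. Each member of $\cP$ arises $O(1)$ times.

In \eqref{Cdef}, dilate $y$ by $p$, translate by $m$, and average over $m\in I(P)$. By \eqref{equiv}, we find that $\gamma_*(p)C_\fb(a,ap/P)$ is the expression \eqref{Fdef} for $F_\fb(ap)$ with two changes. The factor $N(p)1_{p\mid y+m}$ is inserted, and $v_{y,j}(\cdot)$ is replaced by $u_j(y+\cdot)$. All the points $y+m+aph_j$ which then occur are multiples of $p$. By Proposition \ref{compress}, undoing the second change costs $O(\eps|\cP|/n_U)=o(1)$ on average over $p$.

To undo the first change, choose $\alpha_p\in\D$, independent of $y$, to remove the absolute values. It suffices to show that the expression
\[\sum_{p\in PU}\alpha_p\,\E_{m\in I(P)}\big(N(p)1_{p\mid y+m}-1\big)1_\fb(y+m)\prod_j\psi_j(y+m+aph_j)\,v_j(m+aph_j),\]
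maximised in absolute value over $v\in\cF(y)$, has mean $o(n_U)$. Condition on the adelic coordinates outside $\cP$, which fixes $\cF(y)$. After grouping the $p$ by the ideal they generate, the expression is a sum of at most $n_U$ independent bounded terms of mean zero. By \eqref{hoeff}, the maximum has mean $O(((1+\eps|\cP|)n_U)^{1/2})=o(n_U)$.
\end{proof}

We also need to know that $F_\fb$ changes little when $\fb$ is multiplied by a typical prime. We use the entropy decrement argument of \cite{tao}, in the dyadic form of \cite[\S3]{tt}. As in \cite{hlo}, Pinsker's inequality is applied to one prime at a time.

\begin{proposition}[Entropy decrement]\label{bessel}
Fix $\phi$, $\fb$ and a compact set in $V$. For every cube $U$ in this set and every finite set $\mathcal L$ of primes not dividing $\fb$,
\[\limsup_{i\to\infty}\sum_{\fl\in\mathcal L}\frac1{N\fl}\,\E_{n\in\fl\cap PU}|F_{\fb\fl}(n)-F_\fb(n)|^2\ll1,\]
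with an implied constant independent of $U$ and $\mathcal L$.
\end{proposition}

\begin{proof}
We treat each ideal class separately. Thus we assume that $\fl\fc=\pi_\fl\OO$ for all $\fl\in\mathcal L$, where $\fc$ is a fixed ideal and $\pi_\fl$ is balanced. Let $q\in\N$ be divisible by every $\fl\in\mathcal L$. Let $Q\asymp P$ be a multiple of $q$, large enough that all the arguments of the $v_{y,j}$ which occur are distinct modulo $Q$. As $h_0=0$, the conditions on $m$ in \eqref{Fdef} can be absorbed into the factor with $j=0$. Hence $F_{\fb\fl}(n)-F_\fb(n)$ is an integral over $y$, with respect to a complex measure of bounded variation, of
\[\Delta_\fl(n)=\E_{m\in\OO/Q\OO}\big(N\fl\,1_{\fl\mid y+m}-1\big)\prod_jv_j(m+nh_j).\]
Here the functions $v_j:\OO/Q\OO\to\D$ depend on $y$, but not on $\fl$ or $n$. We claim that for all $n_0\in\OO$ and $n_1\in\fc^{-1}$,
\begin{equation}\label{edec}
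\sum_{\fl\in\mathcal L:\ \fl\nmid n_1\fc}\frac{|\Delta_\fl(n_0+\pi_\fl n_1)|^2}{N\fl}\ll1.
\end{equation}
To deduce the proposition, average over $n_0\in q\OO\cap PU$ and over a fixed set of representatives $n_1$ of $\fc^{-1}/q\fc^{-1}$. For each $\fl$, the distribution of $n_0+\pi_\fl n_1$ is within $o(1)$ of the uniform distribution on $\fl\cap PU$. The event $\fl\mid n_1\fc$ has probability $1/N\fl$, and $|\Delta_\fl|\le2$, so the omitted terms contribute $O(1)$.

We now prove \eqref{edec}. Let $\mathbf m$ be uniform in $\OO/Q\OO$, and put $\mathbf Y_\fl=y+\mathbf m\bmod\fl$. For $t\in\fc$ and $0\le j\le k$, let $\mathbf X_j(t)\in\{\pm1\pm\sqrt{-1}\}$ be random variables which are independent given $\mathbf m$, with conditional means $v_j(\mathbf m+n_0h_j+n_1t)$. For each $t\in\fc$, the pair $(\mathbf X(\cdot+t),\mathbf Y+n_1t)$ has the same law as $(\mathbf X,\mathbf Y)$.

Identify $\fc$ with $\Z^d$. Let $\mathbf X^{(s)}$ be the restriction of $\mathbf X$ to $[-C2^s,C2^s)^d$, where $C$ is a large integer. Let $\mathbf Y^{(s)}$ be the tuple of the $\mathbf Y_\fl$ with $2^{ds}\le N\fl<2^{d(s+1)}$. Write $\mathbf H$ for Shannon entropy and $\mathbf I$ for mutual information. Each of these boxes is a union of $2^d$ translates of the previous one, so stationarity gives
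\[2^{-d}\mathbf H(\mathbf X^{(s+1)}\mid\mathbf Y^{(\le s)})\le\mathbf H(\mathbf X^{(s)}\mid\mathbf Y^{(<s)})-\mathbf I(\mathbf X^{(s)}:\mathbf Y^{(s)}\mid\mathbf Y^{(<s)}).\]
The $\mathbf Y_\fl$ are independent. Hence the last mutual information is at least the sum of $\mathbf I(\mathbf X^{(s)}:\mathbf Y_\fl)$ over the $\fl$ in the $s$th range. Telescoping gives
\begin{equation}\label{info}
\sum_{s\ge0}2^{-ds}\sum_{2^{ds}\le N\fl<2^{d(s+1)}}\mathbf I(\mathbf X^{(s)}:\mathbf Y_\fl)\ll1.
\end{equation}
For $\fl$ in the $s$th range, $\Delta_\fl(n_0+\pi_\fl n_1)$ is the expectation of
\[\E_{t\in[0,2^s)^d}\big(N\fl\,1_{\mathbf Y_\fl+n_1t=0}-1\big)\prod_j\mathbf X_j(t+\pi_\fl h_j).\]
If $\fl\nmid n_1\fc$, the indicator confines $t$ to one class modulo $\fl\fc$. The expression is then a bounded function of $(\mathbf X^{(s)},\mathbf Y_\fl)$. Its expectation would vanish if these two variables were independent. Pinsker's inequality therefore gives $|\Delta_\fl(n_0+\pi_\fl n_1)|^2\ll\mathbf I(\mathbf X^{(s)}:\mathbf Y_\fl)$, and \eqref{edec} follows from \eqref{info}.
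\end{proof}

\section{Nilsequence theory}

We now pass to the ultraproduct along a non-principal ultrafilter on the index $i$, using the terminology of \cite[Appendix A]{gtz}. Thus $P$ is an unbounded limit real, the $F_\fb$ are bounded limit functions, and we take standard parts of bounded averages without comment. A \emph{cell} is a set
\[\{n\in{}^*\OO:\ n\equiv b\ (q),\ n/P\in U\},\]
where $q\in\N$, $b\in\OO$ and the cube $U$ are standard.

Let $J$ be a bounded limit function. We write $J^\sharp$ for a continuous function on $\Oh\times V$ whose average over each set $(b+q\Oh)\times U$ equals the average of $J$ over the corresponding cell. If it exists, it is unique. In that case $(J(a\,\cdot))^\sharp(s,t)=J^\sharp(as,at)$ for standard $a\neq0$, since the dilate of a cell is a disjoint union of cells up to an arbitrarily small proportion. We also define $J^\flat\in L^\infty(\Oh^\times\times V^\times)$ by
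\[\frac{\log P}{P^d}\sum_p\Psi(p,p/P)J(p)=\int_{\Oh^\times\times V}\Psi J^\flat\qquad(\Psi\in C_c(\Oh\times V^\times)).\]
This always exists, by \eqref{hecke}.

We use three external results. Identify $\OO$ with $\Z^d$. A \emph{nilsequence} is a function $n\mapsto\Phi(\mathsf g(n)\Gamma)$, where $\mathsf G/\Gamma$ is a standard filtered nilmanifold with $\mathsf G$ connected and simply connected, $\Phi$ is Lipschitz, and $\mathsf g$ is a limit polynomial sequence in $d$ variables. All statements are made on a region $\|n\|\le\kappa P$, with $\kappa$ standard.

\smallskip
\emph{The inverse theorem} \cite{gtz}. Let $s\in\N$ and $\eps>0$. Every $1$-bounded limit function is the sum of a $1$-bounded nilsequence, a bounded function of mean square at most $\eps^2$, and a bounded function of infinitesimal $U^s$ norm. This is the usual reformulation of the inverse theorem, obtained by conditioning on the $\sigma$-algebra generated by the nilsequences. The case of $d$ variables follows from the case of one variable by a Freiman isomorphism.

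\smallskip
\emph{Equidistribution and factorisation} (\cite[Theorems 8.6 and 10.2]{gt} for boxes with equal sides; see \cite[Appendix D]{gtz} for the limit formulation). Call a limit real polynomial \emph{major} if it is the sum of a constant, a polynomial with coefficients in $q^{-1}\,{}^*\Z$ for a standard $q$, and a polynomial in $n/P$ with bounded coefficients. The major polynomials form a $\Q$-vector space which is closed under taking homogeneous parts. If $\mathsf g(n)\Gamma$ is not $\delta$-equidistributed on some cell, then $\vartheta\circ\mathsf g$ is major for some non-trivial horizontal character $\vartheta$. This character belongs to a finite set which depends only on $\delta$, $d$ and the filtered nilmanifold. Furthermore, any finitely many nilsequences can be written simultaneously in the form
\begin{equation}\label{factor}
\Phi(n\bmod q,\ n/P,\ \mathsf g(n)\Gamma)+o(1).
\end{equation}
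Here $q$ is standard, $\Phi$ is continuous and uniformly Lipschitz in its last variable, and $\vartheta\circ\mathsf g$ is not major for any non-trivial horizontal character $\vartheta$.

\smallskip
\emph{Uniformity of the primes.} Let $\Lambda_K$ be the von Mangoldt function of $K$, viewed as a function on $\OO$. Let $\Lambda_{(T)}$ be the multiple of the indicator of the elements coprime to all rational primes below $T$ whose mean is $1/\operatorname{res}_{s=1}\zeta_K$. Kai \cite[\S2]{kai} proves that $\|\Lambda_K-\Lambda_{(T')}\|_{U^s(I(X))}\to0$ as $X\to\infty$, for $T'=\exp((\log X)^{1/10})$ and every $s$. It follows that
\begin{equation}\label{kai}
\lim_{T\to\infty}\limsup_{X\to\infty}\|\Lambda_K-\Lambda_{(T)}\|_{U^s(I(X))}=0.
\end{equation}
Indeed, expand $\|\Lambda_{(T')}-\Lambda_{(T)}\|_{U^s}^{2^s}$ and apply the fundamental lemma of the sieve to each term. The local factors are $1+O_s(N\fp^{-2})$, so the result is $O_s(1/T)+o(1)$.

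\begin{proposition}\label{nil}
Let $F=F_\fb$, and let $a,a'\in\OO\setminus\{0\}$.
\begin{itemize}
\item[(i)] If $J(n)$ is $F(an)$ or $F(an)\overline{F(a'n)}$, then $J^\sharp$ exists.
\item[(ii)] For these $J$ we have $J^\flat=J^\sharp$ almost everywhere on $\Oh^\times\times V^\times$.
\item[(iii)] Let $b_l\ne b_l'$ be natural numbers with $b_l'/b_l\to1$, and put $J_l(n)=F(ab_ln)\overline{F(ab_l'n)}$. Then for every $(s,t)\in\Oh\times V$,
\[J_l^\sharp(s,t/b_l)-F^\sharp(ab_ls,at)\,\overline{F^\sharp(ab'_ls,atb'_l/b_l)}\to0\qquad(l\to\infty).\]
\end{itemize}
\end{proposition}

\begin{proof}
We prove (i) and (iii) in three steps. In each step, the conjugated factor may be a second function $F'$ of the same type as $F$.

\emph{Step 1: nilsequences.} Suppose that $F$ and $F'$ are nilsequences. Then so is $J$. Write it in the form \eqref{factor}. Since $\mathsf g(n)\Gamma$ is equidistributed on every cell, we may take $J^\sharp(s,t)=\int_{\mathsf G/\Gamma}\Phi(s,t,\cdot)$.

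For (iii), write $F(a\,\cdot)$ and $F'(a\,\cdot)$ in the form \eqref{factor} with the same $\mathsf g$. It suffices to show the following for each $\delta>0$: for all large $l$, the pair $(\mathsf g(b_ln)\Gamma,\mathsf g(b_l'n)\Gamma)$ is $\delta$-equidistributed in $(\mathsf G/\Gamma)^2$ on every cell. If not, there is a fixed pair $(\vartheta,\vartheta')\neq(0,0)$ of horizontal characters such that
\[\vartheta(\mathsf g(b_ln))+\vartheta'(\mathsf g(b'_ln))\]
is major for infinitely many $l$. For some degree $e\ge1$, the homogeneous parts $R$ and $R'$ of $\vartheta\circ\mathsf g$ and $\vartheta'\circ\mathsf g$ are not both major. Then $R+(b_l'/b_l)^eR'$ is major for at most one value of $b_l'/b_l$. This ratio takes each value only finitely often, which is a contradiction.

\emph{Step 2: averages and limits.} Properties (i) and (iii) pass from the members of uniformly bounded limit families $(F_\omega)$, $(F'_{\omega'})$ to their integrals against limit measures of bounded mass. To see this, integrate the functions $J^\sharp$ against Loeb measure. Their values are measurable in $(\omega,\omega')$, being limits of averages over cells. Continuity and (iii) follow by dominated convergence.

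Next, suppose that $F$ and $F'$ are altered by bounded functions of mean square at most $\eps^2$ on every cell. Then the averages over cells of all the functions $J$ and $J_l$ change by $O(\eps)$, uniformly in $l$. So (i) and (iii) also pass to limits in this sense.

\emph{Step 3: correlations.} By \eqref{Fdef} and Step 2, it is enough to treat
\[F(n)=\E_{m\in I(P)}\prod_jv_j(m+nh_j)\]
with $1$-bounded limit functions $v_j$. Decompose each $v_j$ by the inverse theorem, with $s=k+2$. The $h_j$ are distinct, so their differences are invertible modulo a rational prime $Q\asymp P$. The generalised von Neumann inequality in $\OO/Q\OO$ shows that the uniform parts contribute a function of $n$ of infinitesimal mean square. This remains true on each cell. The small parts contribute $O_\kappa(\eps)$ at every $n$. What remains is an average over $m$ of nilsequences in $n$. Steps 1 and 2 now give (i) and (iii).

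\smallskip
It remains to prove (ii). For any limit function $\Lambda$ supported on $I(\kappa P)$, bounded or not, we have
\begin{equation}\label{vn}
\Big|P^{-d}\sum_n\Lambda(n)J(n)\Big|\ll\|\Lambda\|_{U^s(I(\kappa P))},\qquad s=2k+2.
\end{equation}
Indeed, $J(n)$ is a bounded average of expressions $\E_{m\in(\OO/Q\OO)^2}\prod_{j=1}^sv_j(m+n\beta_j)$, with $1$-bounded $v_j$ and $\beta_j\in\OO^2$. Put $n=n_1+\dots+n_s$ and replace $m$ by $m-\sum_jn_j\beta_j$. The $j$th factor is then independent of $n_j$, and $s$ applications of the Cauchy--Schwarz inequality give \eqref{vn}.

Let $\Psi$ be a locally constant function on $\Oh$ times a smooth compactly supported function on $V^\times$. Then $\Psi(n,n/P)$ is an absolutely convergent combination of linear phases, which do not affect the $U^s$ norm. By \eqref{kai} and \eqref{vn},
\[P^{-d}\sum_n\Lambda_K(n)\Psi(n,n/P)J(n)=\lim_{T\to\infty}P^{-d}\sum_n\Lambda_{(T)}(n)\Psi(n,n/P)J(n).\]
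By (i) and the continuity of $J^\sharp$, the right side is a constant multiple of $\int_{\Oh^\times\times V}\Psi J^\sharp$. Higher prime powers are negligible, so the left side is a constant multiple of $\int_{\Oh^\times\times V}\Psi J^\flat$. The case $J=1$ shows that the two constants agree.
\end{proof}

\section{Proof of main theorem}

We prove Proposition \ref{model}. Write $F=F_\OO$, $C=C_\OO$ and $\Theta=\gamma_*^\flat$. The function $\Theta$ does not depend on $\phi$. In this section $s$ ranges over $\Oh^\times$, $t$ over $V^\times$, and $a,a'$ over $\OO\setminus\{0\}$. Propositions \ref{iso} and \ref{nil}(ii) give
\begin{equation}\label{key}
F_\fb^\sharp(as,at)=\Theta(s,t)\,C_\fb(a,at)
\end{equation}
for almost all $(s,t)$. Since $|\gamma_*(p)|=1$, they also give
\begin{equation}\label{key2}
\big(F(a\,\cdot)\overline{F(a'\,\cdot)}\big)^\sharp(s,t)=C(a,at)\,\overline{C(a',a't)}.
\end{equation}
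By continuity, \eqref{key2} holds for all $(s,t)$.

\begin{lemma}
The function $\Theta$ agrees almost everywhere with a continuous function of modulus one.
\end{lemma}

\begin{proof}
Put $F_2=(|F|^2)^\sharp$. The case $a=a'$ of \eqref{key2} says that $F_2(as,at)=|C(a,at)|^2$. Apply Proposition \ref{nil}(iii) with $b_l=1+l\cdot l!$ and $b'_l=1+(l+1)!$. Both sequences tend to $1$ in $\Oh$, so
\[|J_l^\sharp(s,t/b_l)|\to|F^\sharp(as,at)|^2.\]
On the other hand, \eqref{key2} gives
\[|J_l^\sharp(s,t/b_l)|^2=F_2(ab_ls,at)\,F_2(ab_l's,atb_l'/b_l)\to F_2(as,at)^2.\]
Therefore
\begin{equation}\label{modulus}
|F^\sharp(as,at)|=|C(a,at)|.
\end{equation}
By hypothesis and \eqref{SC}, we have $C(a,1)\neq0$ for some $a$ and $\phi$. Replacing $\phi$ by $\phi(t_0\,\cdot)$ replaces $C(a,t)$ by $N(t_0)^{-1}C(a,t_0t)$. So for every $t$ we can choose $\phi$ with $C(a,at)\ne0$. The lemma now follows from \eqref{key} and \eqref{modulus}.
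\end{proof}

We take $\Theta$ to be continuous from now on, so that \eqref{key} holds everywhere.

\begin{lemma}\label{char}
There are $\Theta_0\in S^1$ and continuous characters $\chi$ of $\Oh^\times$ and $\xi$ of $V^\times$ such that $\Theta(s,t)=\Theta_0\chi(s)\xi(t)$.
\end{lemma}

\begin{proof}
Suppose that $R$ is a function on $\Oh^\times\times V^\times$ with the following property. For each $\phi$ there is a continuous function $F'$ on $\Oh\times V$ such that
\begin{equation}\label{RF}
R(s,t)F^\sharp(as,at)=F'(as,at)\qquad\text{for all }a,s,t.
\end{equation}
We claim that $R$ is constant. Given $(s,t)$, choose $\phi$ and $a$ with $F^\sharp(as,at)\neq0$. Choose $b_l\in\OO$ with $b_l\to s$ in $\Oh$ and $b_l/l\to t$ in $V$. Applying \eqref{RF} to the triple $(ab_l,1,1/l)$ shows that $R(1,1/l)\to R(s,t)$. The left side does not depend on $(s,t)$, which proves the claim.

Let $s'\in\Oh^\times$. By \eqref{key}, the function $R=\Theta(ss',t)/\Theta(s,t)$ satisfies \eqref{RF} with $F'(z,t)=F^\sharp(zs',t)$. Next let $\ell\in\OO\setminus\{0\}$ be coprime to $\fq$. By \eqref{key} and \eqref{Cdil},
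\[F^\sharp_{\ell\OO}(\ell as,at)=\Theta(s,t/\ell)\gamma_*(\ell)C(a,at)=\gamma_*(\ell)\frac{\Theta(s,t/\ell)}{\Theta(s,t)}F^\sharp(as,at).\]
So $R=\Theta(s,t/\ell)/\Theta(s,t)$ also satisfies \eqref{RF}.

The pairs $(s',t')$ for which $\Theta(ss',tt')/\Theta(s,t)$ is constant form a closed subgroup of $\Oh^\times\times V^\times$. We have shown that it contains $\Oh^\times\times\{1\}$ and the pairs $(1,\ell)$. These generate a dense subgroup, and the lemma follows.
\end{proof}

The character $\chi$ is continuous, so it factors through some $(\OO/\mathfrak f)^\times$. Insert Lemma \ref{char} into \eqref{key}, and use \eqref{Cdil} and the density of $\OO\setminus\{0\}$ in $\Oh$. For $z\in\Oh$ and non-zero $\ell\in\OO$ coprime to $\fq$, we obtain
\begin{align}
C_\fb(a,t)&=\overline{\Theta_0}\,\xi(a/t)\,F_\fb^\sharp(a,t),\label{id1}\\
F^\sharp_\fb(zs,t)&=\chi(s)F_\fb^\sharp(z,t),\label{id2}\\
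F^\sharp_{\ell\fb}(\ell z,t)&=\gamma_*(\ell)\overline\xi(\ell)F^\sharp_\fb(z,t).\label{id3}
\end{align}
By \eqref{SC} and \eqref{id1}, we have $\plim S_x(a)=\xi(a)f(a)$, where $f=\overline{\Theta_0}F^\sharp(\cdot,1)$ is continuous on $\Oh$. The averages of $f$ over the residue classes modulo $i!$ converge uniformly to $f$. By \eqref{id2}, they are $\chi$-isotypic. This is the conclusion of Theorem \ref{main}(ii).

It remains to show that $\gamma_*$ pretends to be $\chi\xi$. Fix $\phi$ with $f\neq0$. Let $\beta$ be one of the periodic approximations to $F^\sharp(\cdot,1)$ just described. We choose it to be non-zero, with modulus $q$ divisible by $\mathfrak f\fq$. For ideals $\fb$ coprime to $q$, put
\[A(\fb)=N\fb\int_{\fb\Oh}F_\fb^\sharp(z,1)\overline{\beta(z)}\,dz.\]
Then $A(\OO)=\int|\beta|^2\neq0$. For non-zero $\ell\in\OO$ coprime to $q$, \eqref{id3} gives
\[A(\ell\fb)=(\gamma_*\overline{\chi\xi})(\ell)A(\fb).\]
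In particular, $\gamma_*\overline{\chi\xi}$ is trivial on the units. It therefore defines a character of the group of principal fractional ideals coprime to $q$. Extend it to a character $\rho$ of the group of all fractional ideals coprime to $q$. Then $A\overline\rho$ is a non-zero function on the class group. After multiplying $\rho$ by a suitable character of the class group, we may assume that
\[A_0=\sum_{\fb\in\mathcal R}A(\fb)\overline\rho(\fb)\ne0,\]
where $\mathcal R$ is a set of representatives of the ideal classes which are coprime to $q$. For every prime $\fl\nmid q$ it follows that
\begin{equation}\label{A0}
(\rho(\fl)-1)A_0=\sum_{\fb\in\mathcal R}\big(A(\fb\fl)-A(\fb)\big)\overline\rho(\fb).
\end{equation}

Fix $\fb\in\mathcal R$, and let $\fl\nmid\fb q$. Then $A(\fb\fl)-A(\fb)$ equals
\[N(\fb\fl)\int_{\fb\fl\Oh}\big(F^\sharp_{\fb\fl}-F^\sharp_\fb\big)(z,1)\overline{\beta(z)}\,dz+N\fb\int_{\fb\Oh}\big(N\fl\,1_\fl(z)-1\big)F^\sharp_\fb(z,1)\overline{\beta(z)}\,dz.\]
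We claim that both terms are square summable with the weights $1/N\fl$. For the first, apply Proposition \ref{bessel} and Jensen's inequality, and let $U$ shrink to the point $1$. This gives
\[\sum_{\fl\nmid\fb}\int_{\fl\Oh}\big|\big(F^\sharp_{\fb\fl}-F^\sharp_\fb\big)(z,1)\big|^2\,dz\ll1,\]
and the claim follows by the Cauchy--Schwarz inequality. For the second term it follows from Bessel's inequality, because the functions $(N\fl)^{-1/2}(N\fl\,1_\fl-1)$ are orthogonal in $L^2(\Oh)$ and have norm at most $1$.

By \eqref{A0}, we conclude that
\[\sum_\fl\frac{1-\operatorname{Re}\rho(\fl)}{N\fl}=\frac12\sum_\fl\frac{|\rho(\fl)-1|^2}{N\fl}<\infty.\]
Since $\gamma_*(n)=\chi(n)\xi(n)\rho(n\OO)$ for $n$ coprime to $q$, the function $\gamma_*$ pretends to be $\chi\xi$. This proves Proposition \ref{model}, and with it Theorem \ref{main}.\qed

\section{Applications}

\begin{proof}[Proof of Corollary \ref{cong}]
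A coset of a subgroup of finite index is a finite union of residue classes $b+q\OO$. The indicator of such a class is
\[\prod_{\fp^e\,\|\,q}\big(1-1_{\fp^e\nmid n-b}\big).\]
On expanding the product, we obtain a linear combination of functions $g(n-b)$, apart from the single point $n=b$. Each $g$ is a $1$-bounded multiplicative function which equals $1$ on the elements coprime to $q$, so $Gg$ is not pretentious. Apply Theorem \ref{main}(i) with $g$ as an additional factor, with the shifts $ah_0,\dots,ah_k,-b$, with dilation $1$, and with $ax$ in place of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chow}]
Suppose that $G(p)=\zeta$ for all prime elements $p$ of degree one, where $\zeta\in S^1\setminus\{1\}$. The remaining primes have a convergent sum of reciprocal norms. By \eqref{unique}, $G$ is not pretentious.

For even $k$, this applies with $\zeta=-1$ to the $(k+1)$th powers of $\lambda_K$, of $\mu_K$ and of $n\mapsto\lambda(N(n))$. Part (i) follows from Theorem \ref{main}(i) with $\phi=1_B$. Part (ii) follows from Corollary \ref{cong}, applied to the subgroup $\Z\alpha_1+\dots+\Z\alpha_d$, with $\phi$ the indicator of the parallelepiped spanned by the $\alpha_i$.

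For part (iii), take $g_j(n)=\exp(2\pi i\,a_j\Omega_K(n)/q_j)$ with $a_j\in\Z$. Here $\zeta=\exp(2\pi i\sum_ja_j/q_j)$. As the $q_j$ are pairwise coprime, $\zeta\ne1$ unless $q_j\mid a_j$ for every $j$. So every non-trivial Fourier coefficient of the distribution in question tends to zero, which is the claimed equidistribution.
\end{proof}

\end{document}
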